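\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\re}{Re}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\allowdisplaybreaks

\begin{document}
\title[Maximally unipotent monodromy in large degree]{Arithmetic and thin maximally unipotent monodromy in large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 22E40; Secondary: 32S40, 33C80}
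\keywords{Hypergeometric group, thin group, symplectic group, random cyclotomic product}

\begin{abstract}
Exactly half of the maximally unipotent hypergeometric groups in $\Sp(4)$ are thin, and Katz asked whether this persists in $\Sp(6)$. Bajpai--Dona--Nitsche found that it does not. We solve the corresponding problem in all large degrees. As $n\to\infty$, almost every such group in $\Sp(2n)$ obeys a simple rule: it is thin if and only if $\frac12$ is the most repeated entry of its parameter $\beta$ and occurs more than a specified constant times $\sqrt n$ times. The proportion of thin groups converges to a limit, given by an integral, that lies strictly between $0$ and $\frac13$.
\end{abstract}

\maketitle

\section{Introduction}

For $n\geq2$, let $\cP_n$ be the finite set of products of cyclotomic polynomials
\[
g=\prod_{m\geq2}\Phi_m^{k_m},\qquad \deg g=2n .
\]
Let $\Gamma_g$ be generated by the companion matrices $A$ of $f=(x-1)^{2n}$ and $B$ of $g$. These are the integral hypergeometric groups with \emph{maximally unipotent monodromy}. Their parameters are $\alpha=(0,\dots,0)$ and the tuple $\beta$ for which the $e^{2\pi i\beta_j}$ are the roots of $g$, so $k_2$ counts the entries $\frac12$ of $\beta$. By Beukers--Heckman \cite[Thm.~6.5]{BH}, $\Gamma_g$ preserves a symplectic form $\Omega$ and is Zariski-dense in $\Sp_\Omega$. It is \emph{arithmetic} if its index in $\Sp_\Omega(\Z)$ is finite, and \emph{thin} otherwise.

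The problem of telling the two kinds apart from the parameters was put forward by Sarnak \cite{Sa}. In low degree the answer is known:
\begin{itemize}
\item for $n=2$ there are $14$ groups $\Gamma_g$, and $7$ are thin \cite{BT,SV,Si};
\item for $n=3$ there are $40$, and $17$ are thin \cite{BDSS,BDNa,BDNt}.
\end{itemize}
Katz had asked whether the even split for $n=2$ recurs for $n=3$, and the negative answer is due to Bajpai, Dona and Nitsche \cite{BDNa}. The last open groups in $\Sp(6)$ with $\alpha\neq0$ have since been settled \cite{RTTW}. There are also new infinite arithmetic families with $\alpha\neq0$ \cite{Sah}, and a Hodge-theoretic thinness criterion in weight three \cite{YZ}. All these works reach the groups $\Gamma_g$ only for $n\leq3$.

We treat large $n$ by means of two criteria. In \cite{BDNa} arithmeticity is proved by finding a group element that moves the direction of a transvection to an orthogonal direction. Our first criterion says that a projective limit of group elements is enough.

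\begin{lemma}\label{lem:arith}
Let $n\geq2$, and let $\Gamma<\Sp_\Omega(\Z)$ be a Zariski-dense subgroup containing a transvection with direction $v$. Suppose that the closure of $\R\cdot\Gamma=\{t\gamma: t\in\R,\gamma\in\Gamma\}$ in $\mathrm{End}(\R^{2n})$ contains a map $\varpi$ with
\[
\Omega(v,\varpi v)=0,\qquad \varpi v\notin\R v,\qquad \Omega(v,\varpi\,\cdot)\notin\R\,\Omega(v,\cdot).
\]
Then $\Gamma$ is arithmetic.
\end{lemma}

For the second criterion, note that a real power series $H=1+\sum_{j\ge1} h_jt^j$ determines a unique function $r$ on the words in two letters $A,C$ such that $r(A^{j-1})=h_j$ and $r(wAw')+r(wCw')=r(w)r(w')$. We call $H$ \emph{positive} if $r\geq0$.

\begin{lemma}\label{lem:thin}
Let $n>4$ and $g\in\cP_n$ with $k_2\geq8$. If $g(t)(1+t)^{-8}(1-t)^{8-2n}$ is positive, then $\Gamma_g$ is thin.
\end{lemma}

Together the two criteria decide almost every case. To state the threshold, put
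\[
N_n=\sqrt{\frac{2n\,\zeta(6)}{\zeta(2)^2\zeta(3)}}\approx0.79\sqrt n,\qquad
\mathcal K(w)=\prod_p\Bigl(1+\bigl((1-\tfrac1p)^{-w}-1\bigr)\frac{p^{w-1}-1}{p^w-1}\Bigr),
\]
and, for $\re z>0$,
\begin{equation}\label{eq:theta}
\Psi(z)=\frac1{2i}\int_{\re w=1/2}\frac{\zeta(2-w)\mathcal K(w)}{\sin\pi w}\,z^{w-1}dw,\qquad
\theta=1+\sup_{z\notin\R}\frac{\re\Psi(z)-\Psi(\re z)}{\log(|z|/\re z)} .
\end{equation}
We shall see that $1\leq\theta<\infty$. Our main result is the following.

\begin{theorem}\label{thm:main}
For all but $o(|\cP_n|)$ polynomials $g\in\cP_n$, the group $\Gamma_g$ is thin if
\[
k_2>\theta N_n\qquad\text{and}\qquad k_2>k_m\ \text{ for all }m\geq3,
\]
and arithmetic otherwise. The proportion of thin groups converges, as $n\to\infty$, to
\[
\kappa=\int_0^{e^{-\theta}}\prod_{m\geq3}\bigl(1-y^{\varphi(m)}\bigr)\,dy,\qquad 0<\kappa<\tfrac13 .
\]
\end{theorem}

Thus Katz's even split fails in every large degree, and neither kind of group is generic. We do not describe the exceptional $g$, and we do not determine $\theta$ numerically.

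Several ideas in the proofs come from elsewhere. In Section~\ref{se:arith}, the extra growth supplied by a parabolic element goes back to Beardon \cite{Be}, and the entropy inequality is a simple relative of the subcritical multislicing estimate of B\'enard--He \cite{BeH}. In Section~\ref{se:thin}, the use of invariant cones follows Brav--Thomas \cite{BT}. The numbers $r(w)$ are specialized ribbon Schur functions, whose positivity is studied in the theory of Koszul algebras and one-dependent processes \cite[Ch.~7]{PP}. Products of cyclotomic polynomials were counted by Boyd--Montgomery \cite{BM}; in Section~\ref{se:random} we sample them by Fristedt's conditioning method \cite{Fr}. The saddle point arguments of Section~\ref{se:appl} are in the manner of Hayman \cite{Ha}. Throughout, $c$ denotes a positive constant that may change from line to line.

\section{Criterion for proving arithmeticity}\label{se:arith}

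We reduce Lemma~\ref{lem:arith} to the following result, which rests on \cite{SV}.

\begin{theorem}[Bajpai--Dona--Nitsche {\cite[Lem.~1]{BDNa}}]\label{thm:bdn}
For $n\geq2$, a Zariski-dense subgroup of $\Sp_\Omega(\Z)$ is arithmetic if it contains two transvections whose directions are linearly independent and $\Omega$-orthogonal.
\end{theorem}

\subsection{Three transvections of a plane}
Fix an integer $D\geq4$. For $i\in\Z/3$ let $S_i$ be the linear map of $\R^3$ that adds $Dy_i$ to $y_{i+1}$ and subtracts it from $y_{i-1}$. The group $G=\langle S_0,S_1,S_2\rangle$ preserves $y_0+y_1+y_2$. On the plane $y_0+y_1+y_2=0$, a non-zero power of $S_i$ maps the set where $|y_j|$ is strictly smallest ($j\neq i$) into the set where $|y_i|$ is. By ping-pong, $G$ is free on the $S_i$ and acts faithfully on this plane.

\begin{proposition}\label{prop:plane}
Let $\eta>0$. If $y\in\Z^3$, if $M=y_0+y_1+y_2$ is large in terms of $D$ and $\eta$, and if $0<|y_0|\leq M^{1-\eta}$, then $y$ has non-trivial stabilizer in $G$.
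\end{proposition}

\begin{proof}
We construct more paths inside a bounded part of the orbit than there are lattice points. Let $N$ be a large integer, fixed while $M\to\infty$.

\step{Step 1: branches.}
In the coordinates $(q,p)=(y_0,y_1)$, the maps $S_1^{-1}$ and $S_0$ are $U=\left(\begin{smallmatrix}1&D\\0&1\end{smallmatrix}\right)$ and $V=\left(\begin{smallmatrix}1&0\\D&1\end{smallmatrix}\right)$. A word
\[
U^{a_1}V^{a_2}\cdots U^{a_{2j-1}}V^{a_{2j}}=\begin{pmatrix}\alpha&\beta\\\alpha'&\beta'\end{pmatrix},\qquad a_i\geq1,
\]
is determined by its first row, and also by its first column. It satisfies $\beta,\alpha'\leq\alpha/D$ and $2^j\leq\alpha\leq\prod(2Da_i)$. As the harmonic series diverges, there are $\epsilon\in(0,1)$ and $a_0$ with $\sum_{a\leq a_0}(2Da)^{-1-2\epsilon}\geq1$. Then $\sum\alpha^{-1-2\epsilon}\geq1$ over the words with given $j$ and all $a_i\leq a_0$. Splitting this sum dyadically, we find a power of two $W$ with
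\[
M^{c/N}\leq W\leq M^{\eta/(1000N)},\qquad c=c(D,\eta),
\]
and a set $\cS$ of $\lceil W^{1+\epsilon}\rceil$ words with $W\leq\alpha<2W$. Put $\cS_i=\cS U^i$ for $i=1,2$. The first rows in $\cS_1$ make an angle $\gg1$ with those in $\cS_2$.

Put $K=W^{100}$ and $\sigma=W^{101}$, and rescale $y$ so that its coordinate sum is $K$. Then $0<|y_0|\leq\sigma^{-8N}$. Let $\cB=\{1\leq q<2,\ 0\leq p<Dq\}$. For $\gamma\in\cS_1\cup\cS_2$ write $\gamma(q,p)=(L,L')$; on $\cB$ we have $L\asymp W$. Applying $S_2^{-k'}S_0^k\gamma$ and then relabelling the coordinates cyclically gives the area-preserving affine map
\[
\psi(q,p)=(q',p'),\qquad q'=K-L-L'-kDL,\quad p'=L-k'Dq' .
\]
Call $\psi$ a \emph{branch} if $\cB\cap\psi^{-1}\cB\neq\emptyset$. Then $k\asymp K/W$ and $k'\asymp W$, so there are at most $\sigma^2$ branches. The linear part of a branch has norm $\asymp\sigma$. The gradient $\nabla p'$ has length $\asymp\sigma$, and its direction is within $o(1)$ of that of $\nabla L$.

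Concatenating branches gives a reduced word in $G$. Each branch ends with its first syllable that is not a power of its own $U$ or $V$. Hence different sequences of $j$ branches give different elements of $G$, followed by the same relabelling.

\step{Step 2: counting branches.}
Let $Q\subset\cB$ be a square of side $W^{-60}$. Let $L,\tilde L$ be non-proportional integral linear forms with coefficients $O(W)$ and values $\asymp W$ on $\cB$. On $Q$, the map $(K/DL,K/D\tilde L)$ is within $O(W^{-21})$ of an affine map with singular values $\gg K/W^3$. It is therefore equidistributed modulo $\Z^2$, with error $O(W^{-20})$ on products of intervals. We use this pairwise independence twice.

A point $x\in\cB$ is mapped into $\cB$ by a branch with given $\gamma$ exactly when
\[
(K-L-L')/DL\in[1/DL,\,2/DL)\pmod 1,
\]
and that branch is then unique. On $Q$, the quantities $L'/L$ and $1/L$ vary by $O(W^{-60})$. By Chebyshev's inequality, outside a set of area $O(W^{-\epsilon})$, each $\cS_i$ supplies $\gg W^\epsilon$ branches with $\psi x\in\cB$.

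Next, let $I(x')$ be the number of branches with $x'\in\psi\cB$. Given $x'=(q',p')\in\cB$ and $k'$, we have $L=p'+k'Dq'$. Since $L'/L=\alpha'/\alpha+O(W^{-2})$, the word $\gamma$ must satisfy
\[
K/DL\in(q'+L)/DL+\alpha'/D\alpha+O(W^{-2})\pmod 1,
\]
and it determines $k$. The fractions $\alpha'/D\alpha$ are $\gg W^{-2}$ apart. So for each $k'$, the number of such $\gamma$ is at most a bounded function of $K/DL$ with mean $O(W^{\epsilon-1})$. Summing over $k'$, we see that on each $Q$ the function $I$ has a majorant with mean and variance $O(W^\epsilon)$. Thus, for a large constant $C_0$, the integral of $I$ over $\{x'\in\cB: I(x')>C_0W^\epsilon\}$ is $O(1)$.

Call $\psi$ \emph{admissible} at $x\in\cB$ if $\psi x\in\cB$ and $I(\psi x)\leq C_0W^\epsilon$. Branches preserve area, so Markov's inequality shows that, outside a set of area $O(W^{-\epsilon})$, each $\cS_i$ supplies at least $cW^\epsilon$ admissible branches.

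An \emph{$r$-cell} is a square of the grid $\sigma^{-r}\Z^2$. Call a $20$-cell \emph{good} if its points have the property just stated and if it is at distance at least $\sigma^{-18}$ from the $O(\sigma^4)$ lines that bound $\cB$, the sets $\psi^{-1}\cB$ and the sets $\psi^{-1}\tilde\psi\cB$. The other $20$-cells meeting $\cB$ have total area $O(W^{-\epsilon})$. The set of admissible branches is constant on a good cell. If $\psi$ is admissible at a point $x$ of a good cell, then the $20$-cell of $\psi x$ meets $\tilde\psi\cB$ for at most $C_0W^\epsilon$ branches $\tilde\psi$.

\step{Step 3: every $N$-cell in $\cB$ meets $Gy$.}
In this step constants may depend on $N$. Define affine functions by $q_{-1}=p$, $q_0=q$ and
\[
q_{j+1}=K-q_{j-1}-(1+a_jD)q_j,
\]
where $a_j\in\Z$ is chosen so that $q_j\leq q_{j+1}<(D+1)q_j$ at the centre of the cell. Then $a_j\asymp K$, and $(q_{3N},q_{3N-1})$ are the coordinates $(y_0,y_1)$ after applying some $\gamma\in G$ of norm $O(K^{3N})$. Moreover $|\partial q_{3N}/\partial q|\asymp K^{3N}$. So $q_{3N}$ vanishes at a point $x$ within $O(K^{-3N})$ of the centre. The point $\gamma x$ is within $O(|y_0|)$ of $\langle S_0\rangle y$. Hence $x$ is within $O(K^{3N}\sigma^{-8N})$ of $Gy$. Both errors are $o(\sigma^{-N})$.

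\step{Step 4: entropy.}
Choose one orbit point in each $N$-cell in $\cB$, and start a random walk uniformly on these points. From a point in a good cell, choose $i\in\{1,2\}$ uniformly, and apply a uniformly chosen admissible branch from $\cS_i$. At any other point the walk dies.

For a random point $X\in\cB$, let $X_r$ be its $r$-cell, and call $2r-\Ent(X_r)/\log\sigma$ its \emph{defect} at scale $r$. The defect is non-decreasing in $r$ and at least $-o(1)$.

Suppose that $X$ lies in good cells, let $X'=\psi X$ be the next point, and let $r\geq21$. Given $X'_r$ there are $O(W^\epsilon)$ choices of $\psi$, and then $O(1)$ choices of $X_{r-1}$. On the other hand $\Ent(\psi\mid X_{r-1})\geq\epsilon\log W-O(1)$. Therefore
\[
\Ent(X'_r)\geq\Ent(X_{r-1})+\Ent(X'_r\mid X_{r-1},\psi)-O(1).
\]
The preimage of an $r$-cell under $\psi$ lies in a strip of width $O(\sigma^{-r-1})$ perpendicular to $\nabla p'$. A strip coming from $\cS_1$ and a strip coming from $\cS_2$ meet in $O(1)$ cells of scale $r+1$. Given $X_{r-1}$, the branch is independent of $X$. Hence
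\[
\Ent(X_{r+1})-\Ent(X_{r-1})\leq2\Ent(X'_r\mid X_{r-1},\psi)+O(1).
\]
So the defect of $X'$ at $r$ is at most the average of the defects of $X$ at $r\pm1$, plus $o(1)$.

Let $u_j(r)$ be the probability of surviving $j$ steps, times the defect of the position conditioned on survival. Conditioning on an event and its complement raises the average defect by at most $o(1)$. Thus
\[
u_{j+1}(r)\leq\tfrac12\bigl(u_j(r-1)+u_j(r+1)\bigr)+o(1)\quad(r\geq21),\qquad u_{j+1}(20)\leq u_{j+1}(21),
\]
and $u_0(r)\leq2\max(r-N,0)+o(1)$. With $\lambda=N^{-2/3}$, induction gives
\[
u_j(r)\leq4\lambda^{-1}e^{-\lambda(N-21)}(\cosh\lambda)^j\cosh\bigl(\lambda(r-\tfrac{41}2)\bigr)+o(1)\qquad(r\geq20).
\]
For $j\leq J=\lfloor N^{4/3}\rfloor$ this yields $u_j(20)\ll Ne^{-N^{1/3}}+o(1)$. A random point outside the good cells has defect at least $\epsilon/101-o(1)$ at scale $20$. So the probability of dying at step $j$ is $O(u_j(20))+o(1)$. For large $N$, the walk therefore survives $J$ steps with probability at least $\frac12$.

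Each choice of a branch has probability $O(W^{-\epsilon})$. So some starting point has at least $\frac12(cW^\epsilon)^J$ surviving paths. Their end points lie among $O(M^2)=W^{O(N)}$ rescaled lattice points. For large $N$ two paths have the same end point, and so a point of $Gy$ has non-trivial stabilizer.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:arith}}
Suppose that $\Gamma$ is thin. Take $v$ primitive, and rescale $\Omega$ so that the transvection is $Tx=x+q(x)v$, where $q=\Omega(v,\cdot)$. Then $\Omega(w,\Z^{2n})\subset\Z$ for all $w\in\Gamma v$. By Theorem~\ref{thm:bdn}, elements $w,w'\in\Gamma v$ with $w'\neq\pm w$ are never orthogonal.

\step{Step 1: each value of $q$ is taken on finitely many $T$-orbits in $\Gamma v$.}
Suppose that $q(w)=q(w')=d\neq0$ and $w\equiv w'\pmod{d^2}$. Then $d^2$ divides $\Omega(w',w)$, so $\Omega(w',T^kw)=\Omega(w',w)-kd^2$ vanishes for some $k$. Hence $T^kw=w'$.

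\step{Step 2: orbit points very close to $v^\perp$.}
Let $Z=v^\perp/\R v$, and extend the quotient map to a linear map $z\colon\R^{2n}\to Z$. If $d_\gamma=q(\gamma v)\neq0$, then
\[
L_\gamma x=\gamma x-d_\gamma^{-1}q(\gamma x)\,\gamma v
\]
induces an endomorphism of $Z$. If $q(x)\neq0$, we can choose $k$ so that $x'=\gamma T^kx$ equals $L_\gamma x+a\,q(x)\gamma v$ with $|a|\leq1$. Then
\begin{equation}\label{eq:step}
|q(x')|\leq|d_\gamma\,q(x)|,\qquad z(x')=L_\gamma z(x)+O_\gamma(|q(x)|).
\end{equation}

Let $t_i\gamma_i\to\varpi$. For large $i$ we have $\gamma_iv\neq\pm v$, so $d_i=d_{\gamma_i}\neq0$. Also $t_id_i\to0$, and
\[
(t_id_i)^2\,d_i^{-1}L_{\gamma_i}x\longrightarrow-q(\varpi x)\,\varpi v .
\]
By hypothesis the limit is a non-zero endomorphism of $Z$. The stabilizer of $v$ in $\Sp_\Omega(\R)$ is transitive on $Z\setminus0$. So, by Zariski density, every non-zero vector of $Z$ is moved out of the kernel of the limit by some $L_h$ with $h\in\Gamma$. By compactness, finitely many $h$ suffice. Hence, for one large $i$ and $\gamma=\gamma_i$, every $z\in Z$ satisfies $|L_\gamma L_hz|\geq3|d_\gamma d_h||z|$ for one of these $h$.

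If $|z(x)|/|q(x)|$ is large, two applications of \eqref{eq:step} now double this ratio, while $|q(x)|$ grows by a bounded factor. The ratio tends to infinity along the vectors $\gamma_iv$, so we can start and iterate. We obtain $\eta>0$ and a sequence of $x\in\Gamma v$ with
\begin{equation}\label{eq:close}
|z(x)|\to\infty,\qquad0<|q(x)|\leq|z(x)|^{1-2\eta}.
\end{equation}

\step{Step 3: the contradiction.}
Take linearly independent $v_0=v,v_1,v_2\in\Gamma v$. Put $c_i=\Omega(v_{i+1},v_{i+2})\neq0$ and $e=\sum c_iv_i$. Then $e$ spans the radical of the span $F$ of the $v_i$. If $v_2$ runs through vectors of $\Gamma v$ completing $v,v_1$ to a basis, the resulting $e$ form a basis of $Z$. So we may assume that $|\Omega(e,x)|\gg|z(x)|$ along our sequence.

Put $y_i=c_i\Omega(v_i,x)$, so that $\sum y_i=\Omega(e,x)$. The conjugate of $T$ with direction $v_i$ subtracts $c_{i+1}c_{i+2}y_i/c_i$ from $y_{i+1}$ and adds it to $y_{i-1}$. A suitable power therefore acts as $S_i$, with $D=4|c_0c_1c_2|$. By \eqref{eq:close}, Proposition~\ref{prop:plane} applies to $\pm y$ for some $x$. We get a word $\gamma$ in these transvections that fixes $y$, and $\gamma$ has infinite order on $F$ because $G$ is free and faithful on $\sum y_i=0$.

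The vector $\gamma x-x$ lies in $F$ and is orthogonal to $F$, so it equals $ae$ for some $a$. If $a\neq0$, the vectors $\gamma^jx=x+jae$ contradict Step~1. If $a=0$, apply Step~1 to the transvection with direction $x$ and to the vectors $\gamma^jv_i$. Two of them differ by a multiple of $x$. Since $x\notin F$, they are equal. Thus $\gamma$ has finite order on $F$, which is again a contradiction. \qed

\section{Criterion for proving thinness}\label{se:thin}

A \emph{system} is a real vector space with endomorphisms $A,C$, a vector $u$ and a functional $\ell$ such that $A+C=u\ell$. Its series are
\[
H(t)=1+t\ell(1-tA)^{-1}u=\sum h_jt^j,\qquad E(t)=1+t\ell(1-tC)^{-1}u=\sum e_jt^j .
\]
From $(1+tC)-(1-tA)=tu\ell$ we get $E(t)=1/H(-t)$ and
\begin{equation}\label{eq:res}
(1-tA)^{-1}=(1+tC)^{-1}+tH(t)\,(1+tC)^{-1}u\,\ell(1+tC)^{-1}.
\end{equation}
Every $H$ arises from a system: let $A$ be multiplication by $X$ on $\R[X]$, and $u=1$. The function $r$ of the introduction is $r(w)=\ell(wu)$. So $H$ is positive exactly when the system has a \emph{positive cone}, meaning a convex cone that contains $u$, is preserved by $A$ and $C$, and on which $\ell\geq0$.

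The \emph{product} of two systems is their direct sum, with $u=(u_1,u_2)$, $\ell=\ell_1+\ell_2$ and
\[
A(x_1,x_2)=(A_1x_1,\ A_2x_2+\ell_1(x_1)u_2),\qquad C(x_1,x_2)=(C_1x_1+\ell_2(x_2)u_1,\ C_2x_2).
\]
Its series is $H_1H_2$, and a direct sum of positive cones is a positive cone.

Call a finite-dimensional system \emph{reciprocal} if $A,C$ are invertible and $H(1/t)=H(t)$. In this case put $v=A^{-1}u$ and $\ell^*=\ell C^{-1}$. Expanding $H$ at infinity gives
\[
\ell(v)=\ell^*(u)=0,\quad \ell^*(v)=h_1,\quad Cv=-u,\quad\ell^*=-\ell A^{-1},\quad A^{-1}+C^{-1}=v\ell^* .
\]
It also shows that $\ell(\gamma u)$ depends only on $H$ for every word $\gamma$ in $A^{\pm1},C^{\pm1}$. In a product, $v$ and $\ell^*$ are the sums of those of the factors.

The companion matrices $A$ and $C=-B$ form a reciprocal system with $H=g/f$. Here $A^{-1}B=1-v\ell$ is a transvection, and we scale $\Omega$ so that $\ell=\Omega(v,\cdot)$. Then $\ell^*=\Omega(\cdot,u)$. We compare this system with the \emph{model system} on $\R^2$,
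\[
\bar A=\begin{pmatrix}1&2\\0&1\end{pmatrix},\quad\bar C=\begin{pmatrix}1&0\\2&1\end{pmatrix},\quad\bar u=\begin{pmatrix}1\\1\end{pmatrix},\quad\bar\ell=(2\ \ 2),\qquad\Theta(t)=\Bigl(\frac{1+t}{1-t}\Bigr)^2,
\]
which has series $\Theta$ and carries a form $\bar\Omega$ normalized in the same way.

\subsection{Proof of Lemma~\ref{lem:thin}}
By hypothesis $H=g/f=\Theta^4H'$, where $H'$ is the positive series of a reciprocal system. Put
\[
d_A=(A-2+A^{-1})v,\qquad d_C=(C-2+C^{-1})v .
\]
These vectors lie in $\ker\ell$, and $d_A+d_C=(h_1-4)v$. In particular $\Omega(d_A,d_C)=0$.

\step{Step 1: words without inverses.}
We show that for $s,s'\in\{d_A,d_C\}$ and every word $w$ in $A,C$,
\begin{equation}\label{eq:base}
\Omega(s,wAs')\geq0,\qquad \ell(As)=\ell^*(s)\geq h_1-4>0 .
\end{equation}
The two values of $\ell(As)=\ell^*(s)$ are $h_2-2h_1$ and $e_2-2e_1$. For $\Theta$ times a positive series, direct multiplication shows that both are at least $2(h_1-4)\geq0$. Here $h_1\geq16$, which gives the second claim.

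Consider the product system for $H''=\Theta H'\Theta$, using the positive quadrant as the cone of the outer factors. Since $\bar A,\bar C\geq1$ entrywise and $\bar\ell(\bar u)=4$, the vectors $(A-1)u,(C-1)u$ lie in the product cone, and $\ell(A-1),\ell(C-1)$ are non-negative on it. Hence $(\ell\pm\ell^*)w(u\pm v)\geq0$ for all signs, when $w$ has length at least $2$. For length $1$ this follows from $h_2\geq2h_1$ and $e_2\geq2e_1$, and for length $0$ it reads $h_1\pm h_1\geq0$. So $H''$ has a positive cone that contains $u\pm v$ and on which $\ell\pm\ell^*\geq0$. The quadrant has the same properties for $\Theta$.

Now use these three cones for $H=\Theta H''\Theta$. The vector $Ad_A=Au-2u+v$ has first component $0$. Its other components have the form $A_iu_i+au_i+v_i$ with $a\geq2$. It therefore lies in the product cone, and likewise so does $Ad_C=Cu-2u-v$. Dually, the functionals
\[
\Omega(d_A,\cdot)=\ell A-2\ell-\ell^*,\qquad\Omega(d_C,\cdot)=\ell C-2\ell+\ell^*
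\]
are non-negative on the cone. This proves \eqref{eq:base}.

\step{Step 2: marked vectors.}
A \emph{marked vector} is a pair $(x,\bar x)=\pm(\gamma s,\bar\gamma\bar v)$, with $s\in\{d_A,d_C\}$ and $\gamma$ in the free group on $A,C$. The model action is faithful and discrete. The stabilizer of $\pm\bar v$ is generated by $A^{-1}C$, which negates $\bar v$, $d_A$ and $d_C$. So over each $\bar\gamma\bar v$ there are two marked vectors, and their sum is $(h_1-4)\gamma v$.

The \emph{slope} of a marked vector is $\rho(x)=\bar\ell^*(\bar x)/\bar\ell(\bar x)$. It is never an odd integer, and
\[
\rho(Ax)=-\frac1{2+\rho(x)},\qquad\rho(Cx)=\frac1{2-\rho(x)},\qquad\rho(Px)=\rho(x)+4,
\]
where $P=-C^{-1}A=1+v\ell$. Let $I_{A^{-1}},I_A,I_C,I_{C^{-1}}$ be the intervals $[-\infty,-1]$, $[-1,0]$, $[0,1]$, $[1,\infty]$. Each letter $X$ maps the three intervals other than $I_{X^{-1}}$ onto $I_X$. The \emph{depth} of $x$ is the least length of a word moving its slope to $0$ or $\infty$. If $\rho(x)$ is interior to $I_X$, then $X^{-1}$ lowers the depth by one. Consequently $P^{-1}$ does not raise the depth if $1<\rho<3$, and lowers it if $3<\rho<\infty$.

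We prove three statements by induction on the total depth $N$ of marked vectors $x,y$.
\begin{enumerate}
\item[(S)] $\Omega(x,y)$ is a non-negative multiple of $\bar\Omega(\bar x,\bar y)$.
\item[(B)] If $|\rho(x)|,|\rho(y)|\leq1$, then $|\Omega(x,y)|\leq|\ell(x)\ell(y)|$.
\item[(B$^*$)] If $|\rho(x)|,|\rho(y)|\geq1$, then $|\Omega(x,y)|\leq|\ell^*(x)\ell^*(y)|$.
\end{enumerate}
The situation is symmetric under exchanging $A$ and $C$, which negates slopes. It is also symmetric under the mirror $(A,C,u,v,\Omega)\mapsto(A^{-1},C^{-1},v,u,-\Omega)$, which exchanges (B) and (B$^*$). We normalize signs so that $\bar\ell(\bar x)\geq0$. For finite slopes, (S) then says that $\Omega(x,y)\geq0$ whenever $\rho(x)\geq\rho(y)$.

We first record two consequences. If (S) holds up to the depth of $x$, and $\rho(x)$ is finite, then $\ell(x)\geq0$ and
\begin{equation}\label{eq:grow}
\ell(Ax)\geq\ell(x)\ \text{ if }\rho(x)\geq-1,\qquad\ell(Ax)\geq2\ell(x)\ \text{ if }\rho(x)\geq0,
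\end{equation}
and symmetrically for $C$. Indeed, $\Omega(d_A,x)\geq0$ means $\ell(Ax)\geq2\ell(x)+\ell^*(x)$. For $\rho(x)\geq0$ we have $\ell^*(x)=\Omega(x,u)\geq0$. For $-1<\rho(x)<0$ write $x=Ax'$; by induction $-\ell^*(x)=\ell(x')\leq\ell(x)$. The same argument shows that $|\ell^*(x)|\leq\ell(x)$ when $|\rho(x)|\leq1$.

Secondly, if all three statements hold up to the total depth of $x,y$, then
\begin{equation}\label{eq:window}
|\Omega(x,y)|\leq\ell(x)\ell(y)\qquad\text{if both slopes are in $[-1,3]$, or both in $[-3,1]$.}
\end{equation}
If both are in $[1,3]$, this is (B$^*$) for $Cx,Cy$. If $|\rho(x)|<1<\rho(y)<3$, then by (S) we have $\Omega(x,y)\leq0\leq\Omega(x,P^{-1}y)=\Omega(x,y)+\ell(x)\ell(y)$. The remaining cases are (B) or symmetric to these.

\step{Step 3: proof of \textup{(S)}.}
If the two slopes are interior to the same $I_X$, apply $X^{-1}$. Otherwise $x=\gamma x_0$ and $y=\gamma'y_0$, where $x_0,y_0$ have depth $0$ and $\gamma^{-1}\gamma'$ is reduced of length $N$. If all its exponents have the same sign, (S) follows from \eqref{eq:base} and the identities $As=-Cs$ and $\bar A\bar v=-\bar C\bar v$.

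Otherwise we translate to a place where the sign changes. Up to the mirror, the pair becomes $(Cy,Ax)$, where the new $x,y$ have total depth at most $N-2$, with $\rho(x)\in[-1,\infty]$ and $\rho(y)\in[-\infty,1]$. If a slope is infinite, then $A=-C$ on that vector, and the pair is a translate of $(y,-x)$ or $(-y,x)$. If both are finite, use
\begin{equation}\label{eq:peel}
\Omega(Cy,Ax)=\ell(x)\ell(y)+\Omega(x,y).
\end{equation}
The right side is non-negative by (S) if $\rho(x)\geq\rho(y)$, and by (B) otherwise. This is the required sign, as $\rho(Cy)>0>\rho(Ax)$.

\step{Step 4: proof of \textup{(B)}.}
If $\rho(x)=0$, then $x=As$. By (S) and \eqref{eq:base},
\[
|\Omega(x,y)|\leq(h_1-4)|\Omega(u,y)|\leq\ell(x)\ell(y).
\]
The case $\rho(y)=0$ is the same. Otherwise the pair is $(Xx,Yy)$, with $X,Y\in\{A,C\}$ and new vectors $x,y$ of finite slope and total depth $N-2$. Up to symmetry there are two cases, and by \eqref{eq:peel} and (S) we must show, respectively,
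\[
|\Omega(x,y)|\leq\ell(Ax)\ell(Ay)\qquad\text{or}\qquad\ell(x)\ell(y)+\Omega(x,y)\leq\ell(Ax)\ell(Cy).
\]
Replacing $x$ by $Px$ changes the left sides by at most $\ell(x)\ell(y)$. It adds $h_1\ell(x)$ to $\ell(Ax)$, so by \eqref{eq:grow} it raises the right sides by at least as much. We may thus assume $\rho(x)\in[-1,3]$. In the same way we may assume $\rho(y)\in[-1,3]$ in the first case, and $\rho(y)\in[-3,1]$ in the second.

The first case now follows from \eqref{eq:window} and \eqref{eq:grow}. In the second, let $k\in\{0,1,2\}$ count which of $\rho(x)>0$ and $\rho(y)<0$ hold. Then $\Omega(x,y)\leq k\,\ell(x)\ell(y)$: use (S) for $k=0$, use \eqref{eq:window} for $k=1$, and use \eqref{eq:window} with $y$ or $Py$ for $k=2$. By \eqref{eq:grow} the right side is at least $2^k\ell(x)\ell(y)$, and $1+k\leq2^k$. This completes the induction.

\smallskip
By (S), $\Omega(d_A,w)\,\Omega(d_C,w)\geq0$ for every $w\in\Gamma_gv$. The vectors $d_A,d_C$ are linearly independent, because $v$ is cyclic for $A$ by irreducibility. So the orbit of $\R v$ is not dense in projective space. An arithmetic group contains transvections in all rational directions, and has a dense orbit. Hence $\Gamma_g$ is thin. \qed

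\subsection{A test for positivity}
The next lemma reduces the positivity of all words to conditions on Taylor coefficients. Write $b_j=\binom{a+j-1}{j}$ for the coefficients of $(1-t)^{-a}$.

\begin{lemma}\label{lem:pos}
Let $H_0=\sum h_jt^j$ and $E_0=1/H_0(-t)=\sum e_jt^j$ satisfy $h_0=1$, $h_j\geq0$, $e_j>0$ and $e_{i+j}\leq e_ie_j$. Let $a\geq1$ be an integer such that $[t^j]H_0E_0^3\leq b_j/6$ for all $j\geq1$. Then $H_0(t)(1-t)^{-2a}$ is positive.
\end{lemma}

\begin{proof}
Realize $(1-t)^{-a}$ on $\R^a$, with all entries of $u,\ell$ equal to $1$ and $A$ the lower triangular matrix of ones. Then $A,C\geq0$ entrywise. Realize $H_0$ on the span of the $C^iu$, with the seminorm $\|x\|=\sup_{i\geq0}|\ell(C^ix)|/e_i$. Put $m_j=[t^j]H_0E_0^2$. Submultiplicativity and \eqref{eq:res} give
\[
\|C^jx\|\leq e_j\|x\|,\quad\|C^{j-1}u\|\leq e_j,\quad\|A^jx\|\leq m_j\|x\|,\quad\|A^{j-1}u\|\leq m_j .
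\]
By hypothesis, $m_j$ and $e_1m_{j-1}$ are at most $b_j/6$ for $j\geq1$.

In the product system for $(1-t)^{-a}H_0\,(1-t)^{-a}$, consider two conditions on a vector $(x_-,x_0,x_+)$ with $x_\pm\geq0$:
\[
\text{(I)}\ \ \|x_0\|\leq\tfrac12\ell(x_+);\qquad\text{(II)}\ \ x_-\geq\lambda u\text{ and }\|x_0\|\leq3e_1\lambda\text{ for some }\lambda\geq0 .
\]
Since $e_1\leq a/6$, each implies $\ell\geq0$, and the vector $u$ satisfies both. It suffices to show that $C^j$ turns (I) into (II) and that $A^j$ turns (II) into (I), for all $j\geq1$.

Assume (I), and put $s_i=\ell(C^ix_+)\geq0$. At step $i+1$ the first component receives $u$ with the coefficient
\[
\ell(C^ix_0)+\sum_{k\leq i}e_{i-k}s_k\ \geq\ \lambda_i:=\tfrac12\sum_{k\leq i}e_{i-k}s_k .
\]
After $j$ steps the middle component has seminorm at most $\frac12e_js_0+\sum_{k<j}e_{j-k}s_k\leq3e_1\lambda_{j-1}$. This is (II).

Assume (II), and put $s_i=\ell(A^ix_-)\geq\lambda b_{i+1}$. At step $i+1$ the last component receives $u$ with the coefficient
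\[
\ell(A^ix_0)+\sum_{k\leq i}h_{i-k}s_k\ \geq\ s_i-3e_1\lambda m_i\ \geq\ \tfrac12s_i .
\]
After $j$ steps, $\ell$ of the last component is thus at least $\frac12\sum_{i<j}b_{j-i}s_i$. The middle component has seminorm at most $3e_1\lambda m_j+\sum_{i<j}m_{j-i}s_i\leq\frac14\sum_{i<j}b_{j-i}s_i$. This is (I).
\end{proof}

\section{Random products of cyclotomic polynomials}\label{se:random}

Put $\nu_m=1/(e^{s\varphi(m)}-1)$, where $s=s_n>0$ is defined by $\sum_{m\geq2}\varphi(m)\nu_m=2n$. We use the asymptotic $\#\{m:\varphi(m)\leq x\}\sim\zeta(2)\zeta(3)x/\zeta(6)$, see \cite{Ba}. It gives $sN_n\to1$. Let
\[
\cW=\{re^{ix}:\ \exp(-n^{0.001})\leq1-r\leq n^{-0.05},\ |x|\leq n^{-0.05}\}.
\]
Call $g\in\cP_n$ \emph{typical} if $k_m\leq\log^2n/(s\varphi(m))$ for all $m$, and
\begin{equation}\label{eq:typ}
\Bigl|\sum_{m\geq3}(k_m-\nu_m)\log\Bigl|\frac{\Phi_m(-t)}{\Phi_m(-1)}\Bigr|\Bigr|\leq n^{0.499}\qquad(t\in\cW).
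\end{equation}

\begin{lemma}\label{lem:random}
A uniformly random $g\in\cP_n$ is typical with probability $1-o(1)$. The sequence $(sk_m)_{m\geq2}$ converges in law, for the supremum norm, to $(\xi_m/\varphi(m))_{m\geq2}$, where the $\xi_m$ are independent exponential variables of mean $1$.
\end{lemma}

\begin{proof}
Take independent $k_m$ with $\Pr(k_m\geq k)=e^{-sk\varphi(m)}$. They have means $\nu_m$. Conditioned on $\Sigma=\sum\varphi(m)k_m$ being $2n$, they are uniform on $\cP_n$. The variance of $\Sigma$ is $\asymp s^{-3}$, and Lyapunov's central limit theorem applies.

For $|x|\leq s^{1/2}$, the $m$ with $\varphi(m)\leq\min(1/s,1/|x|)$ bound the characteristic function of $\Sigma$ by $\exp(-c\min(x^2s^{-3},1/|x|))$. For $s^{1/2}\leq|x|\leq\pi/2$, the factors $m=3,4,6$ bound it by $O(|s/x|^3)$. For $\pi/2\leq|x|\leq\pi$, the factor $m=2$ is $O(s)$, and the others have period $\pi$. So Fourier inversion gives the local limit theorem for $\Sigma$. In particular $\Pr(\Sigma=2n)\asymp s^{3/2}$.

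The conditional probability that $k_m\geq a_m$ for all $m$ is
\[
e^{-sa}\Pr(\Sigma=2n-a)/\Pr(\Sigma=2n),\qquad a=\sum a_m\varphi(m).
\]
This is $(1+o(1))e^{-sa}$ for $a=O(1/s)$, and $O(e^{-sa})$ always. The convergence in law follows.

It remains to show that typicality fails with probability $o(s^{3/2})$ in the independent model. This is clear for the bounds on the $k_m$. Conditioning on these bounds preserves independence and changes the means negligibly. The logarithm in \eqref{eq:typ} is $O(m^2n^{-0.05})$ for $m\leq n^{0.02}$. It is $O(m^{o(1)}n^{0.001})$ in general, because $\Phi_m(t)=\prod_{d\mid m}(1-t^d)^{\mu(m/d)}$. So the squared ranges of the summands add up to at most $n^{0.99}$. By Hoeffding's inequality, a deviation of $\frac12n^{0.499}$ at a given $t$ has probability $O(\exp(-cn^{0.008}))$. It suffices to control a net of $\exp(O(n^{0.001}))$ points.
\end{proof}

Let $g$ be typical. Its roots have order at most $\sqrt n\log^3n$, so distinct roots are at least $n^{-2}$ apart. Let $\tau(m)$ be the number of divisors of $m$. The product formula for $\Phi_m$ gives $|\Phi_m'/\Phi_m|\leq\tau(m)/(1-|t|)$. It also shows that $\log|\Phi_m(t)|$ is within $O(\tau(m)\log m)$ of the logarithm of the distance from $t$ to the roots of $\Phi_m$. Hence, for $|t|<1$,
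\begin{gather}
|g'(t)/g(t)|\leq n^{0.51}/(1-|t|),\label{eq:bloch}\\
\log|g(t)|=k\log|t-\omega|+O(n^{1/2+o(1)}),\label{eq:near}
\end{gather}
where $\omega$ is a root nearest to $t$ and $k$ is its multiplicity. Near $-1$ we need more precision.

\begin{lemma}\label{lem:field}
There are holomorphic functions $\Psi_n$ on $\re z>0$ with the following properties. For typical $g$ with $sk_2$ bounded, uniformly for $t=e^{-sz}\in\cW$ with $|\operatorname{Im}sz|\le\pi$,
\begin{equation}\label{eq:field}
-s\log|g(-t)|=\mathrm{const}-s(k_2-\nu_2)\log|z|+\re\Psi_n(z)+o(1).
\end{equation}
Moreover, for such $z$:
\begin{enumerate}
\item[(a)] $\Psi_n\to\Psi$ locally uniformly, and $\Psi_n(z)\ll(\re z)^{-1/2}$;
\item[(b)] $\re\Psi_n(z)=O(1)$ for $|z|\geq1$;
\item[(c)] $\re\Psi_n(z)=-\log|z|+c_n+O(|z|)+o(1)$ for $|z|\leq1$, with $c_n$ bounded.
\end{enumerate}
Finally $1\leq\theta<\infty$, and uniformly
\begin{equation}\label{eq:maxmod}
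\re\Psi_n(z)-\Psi_n(\re z)\leq(\theta-1+o(1))\log(|z|/\re z)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Put $\gamma_d=\sum_j\mu(j)\nu_{dj}$. The Mellin transform of $1/(e^x-1)$ is $\Gamma(w)\zeta(w)$. Summing over $j$ by an Euler product gives
\[
\gamma_d=\frac1{2\pi i}\int\Gamma(w)(sd)^{-w}\mathcal K_d(w)\,dw,\qquad
\mathcal K_d(w)=\prod_{p\mid d}(1-\tfrac1p)^{-w}\prod_{p\nmid d}\frac{1-(p-1)^{-w}}{1-p^{-w}} .
\]
The last product is holomorphic and $\exp(O(|w|^{1/2}))$ for $\re w\geq\frac12$, uniformly in $d$. It vanishes for odd $d$. Integrating on $\re w=\frac12$ or $\re w=3$ gives
\[
\gamma_d\ll\chi(s\varphi(d)),\qquad\chi(u)=\min(u^{-1/2},u^{-3}).
\]
Define $\Psi_n(z)=-s\sum_d\gamma_d\log(1-e^{-sdz})$. Since only even $d$ occur,
\[
\re\Psi_n(z)=-s\sum_{m\geq1}\nu_m\log|\Phi_m(-t)|.
\]
Separating $m=1,2$ and using \eqref{eq:typ} gives \eqref{eq:field}.

All moments of $d/\varphi(d)$ over $d\leq D$ are bounded. This gives the bound in (a). On $\re w=\frac12$, the local factors of $\mathcal K_d(w)$ are $1+O_w(1/p)$ for $p\mid d$ and $1+O_w(p^{-3/2})$ otherwise. So the mean value of $\mathcal K_d(w)$ over $d$ is the product of the local means, which is $\mathcal K(w)$. By partial summation and dominated convergence,
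\[
\Psi_n(z)\to\frac{-1}{2\pi i}\int\Gamma(w)\mathcal K(w)\int_0^\infty u^{-w}\log(1-e^{-uz})\,du\,dw=\Psi(z),
\]
because the inner integral is $-\Gamma(1-w)\zeta(2-w)z^{w-1}$.

For (b) and (c), split the sum into dyadic blocks $D\leq d<2D$, and put $u=sD$. In each block $\sum\gamma_d^2\ll D\chi(u)^2$. If $u|z|\leq\frac14$, then $\log|1-t^d|=\log(sd|z|)+O(u|z|)$.

If $u|z|>\frac14$, we claim that $\sum\log^2|1-t^d|\ll D$. This is clear when $u\re z\geq\frac18$. Otherwise the arguments of the $t^d$ form a progression of total length $\gg1$ and step at most $n^{-0.05}$. The $O(Dn^{-0.05})$ terms adjacent to multiples of $2\pi$ contribute $O(n^{0.002})$ each. The others are bounded by comparison with $\int\log^2|1-e^{ix}|\,dx$. By Cauchy--Schwarz we conclude that
\[
\re\Psi_n(z)=-s\sum_{u|z|\leq1/4}\ \sum_{D\le d<2D}\gamma_d\log(sd|z|)+O\Bigl(\sum_uu\chi(u)\min(u|z|,1)\Bigr).
\]
This gives (b). For (c), extend the first sum to all $d$, at a cost of $O(|z|)$, and use $s\sum\gamma_d=s\nu_1=1+O(s)$.

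The bounds pass to the limit $\Psi$. They show that $\re\Psi(z)-\Psi(\re z)$ is bounded above, and that $\re\Psi-\Psi(x)$ is bounded on $|z-x|\leq x/2$, uniformly in $x>0$. By Cauchy's estimates, $\re\Psi(x+iy)-\Psi(x)\ll y^2/x^2$ for $|y|\le x/4$. So $\theta<\infty$. Letting $z\to\infty$ along a ray gives $\theta\geq1$.

To prove \eqref{eq:maxmod}, pass to a subsequence along which $\re z$ and $|z|$ converge in $[0,\infty]$. If $\re z\to\infty$, use (a). If $z\to0$, use (c). If $z$ converges in the open half-plane, use \eqref{eq:theta}. In the remaining cases $|z|/\re z\to\infty$, and the left side is bounded above.
\end{proof}

\section{Application of the two criteria}\label{se:appl}

We use the system $A$, $C=-B$ attached to $g$. Its series are
\[
H(t)=\frac{g(t)}{(1-t)^{2n}},\qquad E(t)=\frac{(1+t)^{2n}}{g(-t)} .
\]
For $k\in\Z$ put $\varepsilon_k=\ell(C^{k-1}u)=-\Omega(v,C^kv)$. This is an odd function of $k$, and for $k\geq1$ it is the Taylor coefficient $e_k$ of $E$.

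\subsection{Oscillating coefficients force arithmeticity}
Expressions divided by $\omega$ are read as limits when $\omega=0$.

\begin{proposition}\label{prop:osc}
Let $g\in\cP_n$ be given for a sequence $n\to\infty$. Suppose that there are fixed $\omega\in[0,\pi)$ and $\delta\in\R$, and integers $l\geq1$ and reals $a\neq0$, $r<1$ depending on $n$, such that
\begin{enumerate}
\item[(i)] $\varepsilon_{l+k}/a\to\sin((k+\delta)\omega)/\omega$ for each $k\in\Z$;
\item[(ii)] $\varepsilon_{l+k}/a\ll(1+|k|)^2r^{-|k|}$ uniformly in $k\in\Z$;
\item[(iii)] $r\to1$ and $l^2r^{-l}\leq e^{o(n)}|a|$.
\end{enumerate}
Then $\Gamma_g$ is arithmetic for all large $n$ in the sequence.
\end{proposition}

\begin{proof}
We may pass to subsequences freely. After a bounded shift of $l$, we have $0\leq\delta<1$. If $\delta>0$, take the upper signs below and $l'=l-1$. If $\delta=0$, take the lower signs and $l'=l$.

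\step{Step 1: a kernel with a transversal zero.}
Norm $\R^{2n}$ by $\|x\|=\sup_{i\in\Z}|\ell(C^ix)|\,r^{|i|}(1+|i|)^{-2}$. Then $\|C^k\|\leq(1+|k|)^2r^{-|k|}$. Put
\begin{align*}
\chi^+_x(z)&=\ell(1+zC)^{-1}x,&Z^+(z)&=a^{-1}C^{l'}(1+zC)^{-1}u,\\
\chi^-_x(z)&=\ell^*(1+zC^{-1})^{-1}x,&Z^-(z)&=a^{-1}C^{l'}(1+zC^{-1})^{-1}v .
\end{align*}
By (ii), these functionals and vectors are bounded uniformly in $n$ on compact subsets of $|z|<1$. By \eqref{eq:res} and its mirror image, for either sign and $j\geq1$,
\begin{equation}\label{eq:word}
C^{l'}A^{\pm j}x=(-1)^jC^{l'\pm j}x+a\,[z^{j-1}]\,H(z)\chi_x^\pm(z)Z^\pm(z).
\end{equation}
Now put
\[
K(z,w)=\chi^\pm_{Z^+(z)}(w)=\pm\chi^+_{Z^\pm(w)}(z)=a^{-1}\sum_{i,m\geq0}\varepsilon_{l+i\pm m}(-z)^i(-w)^m .
\]
This converges locally uniformly on the bidisc. For $z,w\in(0,1)$ the limit is
\[
\frac{\sin\bigl(\omega(\delta-\vartheta(z)\mp\vartheta(w))\bigr)}{\omega\,|1+ze^{i\omega}|\,|1+we^{i\omega}|},\qquad\vartheta(z)=\frac{\arg(1+ze^{i\omega})}\omega .
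\]
The function $\vartheta$ increases from $0$ to $\frac12$ with positive derivative. By our choice of sign, the limit has a zero in $(0,1)^2$ at which both partial derivatives $\kappa_1,\kappa_2$ are non-zero. Choose real $(z_n,w_n)$ converging to this zero, with $K(z_n,w_n)=0$.

\step{Step 2: powers of $A$ are Gaussian.}
We have $\log H=\sum p_kz^k/k$, where $p_k$ is $2n$ minus the $k$-th power sum of the roots of $g$. So $0\leq p_k\leq4n$, and $p_1=2n-\sum k_m\mu(m)\geq n$. Hence $|H(z_ne^{ix})|\leq H(z_n)e^{-cnx^2}$ for $|x|\le\pi$. The second derivative of $-\log H(z_ne^{ix})$ at $x=0$ is $\asymp n$, and the third derivative is $O(n)$.

Put $\xi=\sqrt n(z-z_n)$ and $\mathcal L(F)=[z^{j-1}](HF)/[z^{j-1}]H$. Apply Cauchy's formula on $|z|=z_n$, with $x$ scaled by $n^{-1/2}$. We find $s_1>0$ such that, for any fixed $\tau\in\R$ and a suitable $j=z_nH'(z_n)/H(z_n)+O(\sqrt n)$,
\[
\mathcal L(\xi)\to\tau,\qquad\mathcal L(\xi^2)\to\tau^2-s_1,\qquad\mathcal L(F)\ll\sup_{|z|=z_n}\frac{|F|}{(1+|\xi|)^3} .
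\]
Also $[z^{j-1}]H\geq e^{cn}$. By (iii), the first term of \eqref{eq:word} is exponentially small compared with $|a|\,[z^{j-1}]H$. The same holds at $w_n$, with a constant $s_2>0$. There we choose the exponent $j'$ corresponding to $\tau=0$.

\step{Step 3: reduction to $2\times2$ matrices.}
Define
\[
\Pi x=\bigl(\sqrt n\,\chi^+_x(z_n),\ (\chi_x^+)'(z_n)\bigr),\qquad\Pi'x=\bigl(\sqrt n\,\chi^\pm_x(w_n),\ (\chi_x^\pm)'(w_n)\bigr),
\]
and $\|x\|_*=\|x\|+|\Pi x|$. Let $\|x\|_*\leq1$ and $\Pi x=(x_1,x_2)$. Then $\sqrt n\chi^+_x(z)=x_1+x_2\xi+O(|\xi|^2/\sqrt n)$, and $\sqrt nK(z,w_n)=(\kappa_1+o(1))\xi+O(|\xi|^2/\sqrt n)$. Multiply $C^{l'}A^j$ by $\sqrt n/(a[z^{j-1}]H)$. By \eqref{eq:word}, it then sends $x$ to a vector $y$ with
\[
\|y-(x_1+\tau x_2)Z^+(z_n)\|=o(1),\qquad
\Pi'y=\begin{pmatrix}\kappa_1\tau&\kappa_1(\tau^2-s_1)\\\kappa_2&\kappa_2\tau\end{pmatrix}\Pi x+o(1).
\]
The same computation applies to $C^{l'}A^{\pm j'}$, with the two variables exchanged. The map
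\[
(x_1,x_2)\mapsto\pm\bigl(x_1(Z^\pm)'(w_n)/(\kappa_2\sqrt n)+x_2Z^\pm(w_n)/\kappa_1\bigr)
\]
is bounded for $\|\cdot\|_*$, and after a correction of size $o(1)$ it is a right inverse $I$ of $\Pi$. We conclude that a scalar multiple $G_\tau$ of $C^{l'}A^{\pm j'}C^{l'}A^j$ satisfies
\[
\|G_\tau-IM_\tau\Pi\|_*\to0,\qquad
M_\tau=\begin{pmatrix}-\kappa_2^2s_2&-\kappa_2^2s_2\tau\\\kappa_1^2\tau&\kappa_1^2(\tau^2-s_1)\end{pmatrix}.
\]

\step{Step 4: a dense subgroup of $\mathrm{PSL}_2(\R)$.}
The determinant of $M_\tau$ is positive, and its trace vanishes at some $\tau_0>0$. Fix $\tau_1\neq\tau_0$ close to $\tau_0$. In $\mathrm{PSL}_2(\R)$, the elements $M_{\tau_0},M_{\tau_1}$ are elliptic with different fixed points, and the second is not an involution. So they generate a non-elementary group. J\o rgensen's inequality \cite{Jo} states that $|\mathrm{tr}^2X-4|+|\mathrm{tr}[X,Y]-2|\geq1$ if $\langle X,Y\rangle$ is discrete and non-elementary. It fails for $X=M_{\tau_0}^{-1}M_{\tau_1}$ and $Y=M_{\tau_0}$. The group is therefore not discrete, and hence dense. As the generators are elliptic, the semigroup that they generate is dense too. All these conditions are open in the pair of matrices.

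For large $n$, the map $G_{\tau_0}$ has a dominant pair of simple non-real eigenvalues. The projection $\pi$ onto the corresponding real plane $F$ is $I\Pi+o(1)$. It is a limit of multiples of powers of $G_{\tau_0}$, so it lies in the semigroup $\overline{\R\cdot\Gamma_g}$. In the coordinates $\Pi$, the maps $\pi G_{\tau_i}|_F$ converge to $M_{\tau_i}$. So for large $n$, the semigroup contains $Y\pi$ for every $Y\in\mathrm{SL}(F)$.

By Zariski density there is $v'\in\Gamma_gv$ that lies in neither $F$ nor $\ker\pi$, and is orthogonal to neither. Choose $Y$ with $Y\pi v'\perp v'$. Then $\varpi=Y\pi$ satisfies the hypotheses of Lemma~\ref{lem:arith} for the direction $v'$.
\end{proof}

\subsection{The arithmetic cases}\label{ss:arith}
In this subsection and the next, $g=g_n$ is a sequence of typical polynomials such that $sk_m\to X_m$ uniformly in $m$. The $X_m$ are distinct positive numbers tending to $0$. Note that $s(k_2-\nu_2)\to X_2-1$.

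\step{Case 1: the largest $X_m$ has $m\geq3$.}
For large $n$, the poles of $E$ of highest order are the roots $t_0$ of $\Phi_m(-t)$. Their order is $d=k_m\asymp\sqrt n$. By \eqref{eq:near}, the leading coefficient at $t_0$ has modulus $|1+t_0|^{2n}e^{o(n)}$. So the pair $e^{\pm i\omega}$ nearest to $1$ dominates, and for $l$ large in terms of $n$,
\[
\varepsilon_l=b_n\,l^{d-1}\bigl(\sin(\omega l+\omega_n)+O(e^{-cn})\bigr),\qquad b_n>0 .
\]
For such $l$ we also have $\varepsilon_{l+k}\ll b_n(l+|k|)^{d-1}\leq b_nl^{d-1}e^{d|k|/l}$. Take $l$ very large, $a=\omega b_nl^{d-1}$ and $r=e^{-d/l}$. Along any subsequence on which the phase converges, Proposition~\ref{prop:osc} applies. So $\Gamma_g$ is arithmetic for large $n$.

\step{Case 2: $X_2<\theta$, and $X_2$ avoids a fixed countable set containing $1$.}
We first find $r\to1$ and $\beta\to0$, with $1-r,\beta\geq1/n$, such that for each $\eta>0$
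\begin{equation}\label{eq:conc}
|E(re^{ix})|\leq e^{-c(\eta)\sqrt n}\max_{|t|=r}|E(t)|\qquad\text{if }|x|\le\pi,\ \bigl||x|-\beta\bigr|\geq\eta\beta .
\end{equation}
The range $|x|\geq n^{-0.05}$ is harmless, by \eqref{eq:bloch} and the factor $(1+t)^{2n}$. In the remaining range we use Lemma~\ref{lem:field}.

If $X_2<1$, take $r=1-n^{-1/3}$ and write $x=n^{-1/4}y$. Then $\Psi_n\to0$. Up to a constant, $s\log|E|$ converges to $(1-X_2)\log|y|-cy^2$, and it tends to $-\infty$ along any sequence with $y\to0$ or $|y|\to\infty$. The limit has exactly two maxima $\pm y_0$. Take $\beta=n^{-1/4}y_0$.

If $1<X_2<\theta$, then by \eqref{eq:theta} there is a rational $x_0>0$ for which
\[
y\mapsto\re\Psi(x_0+iy)-(X_2-1)\log|x_0+iy|
\]
is not maximal at $y=0$. By (b) it tends to $-\infty$ with $|y|$, as do its approximants, uniformly. Its maximum is a convex function of $X_2$. Where that function is differentiable, the derivative determines $|y|$ at the maxima. So outside a countable set of $X_2$, for every rational $x_0$, the maximum is attained at a single pair $\pm y_0$. Take $r=e^{-sx_0}$ and $\beta=sy_0$. The factor $|1+t|^{2n}$ decreases with $|y|$, and varies by a bounded factor for bounded $y$. This proves \eqref{eq:conc}.

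Put $a_k=e_kr^k$ for $k\geq0$ and $a_k=0$ for $k<0$. Let $M=a_{k_0}$ have the largest modulus, so $|M|\geq1$. Cauchy's estimate on $|t|=\sqrt r$ gives $|a_k|\leq r^{k/2}e^{O(n)}$. Hence $k_0\leq n^3$ and $\max_{|t|=r}|E|\ll n^3|M|$. We claim that, uniformly in $k$,
\begin{equation}\label{eq:rec}
a_{k+1}-2a_k\cos\beta+a_{k-1}=o(\beta^2|M|).
\end{equation}
The left side is a Fourier coefficient of $(2\cos x-2\cos\beta)E(re^{ix})$. Cut off the first factor smoothly at distance $2\eta\beta$ from $\pm\beta$. The resulting function has Fourier coefficients of total modulus $O(\eta\beta^2)$, so it contributes $O(\eta\beta^2|M|)$. The rest is negligible by \eqref{eq:conc}, and $\eta$ is arbitrary.

Since $|a_{k_0\pm1}|\leq|M|$, \eqref{eq:rec} gives $a_{k_0+1}=M(1+O(\beta^2))$. Solving the recurrence, for $0\leq k\leq\pi/\beta$ we obtain
\[
a_{k_0+k}=M(\cos k\beta+o(1)),\qquad a_{k_0+k+1}-a_{k_0+k}=-M\beta(\sin k\beta+o(1)).
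\]
So the sign changes at some $l$ with $(l-k_0)\beta\to\pi/2$. Along a subsequence, $a_{l+k}/(-M\beta)\to k+\delta$ for each $k$. By \eqref{eq:rec}, $a_{l+k}\ll|M|\beta(1+|k|)^2$ for all $k$.

Take $a=-M\beta r^{-l}$ and $\omega=0$. Then (i) and (iii) hold, and so does (ii) for $l+k\geq1$. For $l+k\leq0$, (ii) follows from $|\varepsilon_{l+k}|\leq|M|r^{-|k|}$ and $|k|\geq l\gg1/\beta$. So $\Gamma_g$ is arithmetic for large $n$.

\subsection{The thin case}\label{ss:thin}
Suppose that $X_2>2\eta+\max(\theta,X_3,X_4,\dots)$ for some $\eta>0$. Put $b=2\lfloor n^{0.9}\rfloor$ and $2a=2n-8-b$, and let
\[
H_0(t)=\frac{g(t)}{(1+t)^8(1-t)^b},\qquad E_0(t)=\frac{(1+t)^b(1-t)^8}{g(-t)} .
\]
By Lemma~\ref{lem:thin}, it suffices to verify the hypotheses of Lemma~\ref{lem:pos} for large $n$. Write $t=re^{ix}$ with $|x|\leq\pi$, and $R=|1-t|/(1-r)$.

\step{Step 1: bounds on circles.}
By \eqref{eq:bloch},
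\begin{equation}\label{eq:crude}
\log|g(\pm t)/g(\pm r)|\ll n^{0.51}\log R .
\end{equation}
For bounded $R$ this is Taylor's formula, as the left side is even in $x$. For large $R$, integrate along a path through the radius $1-|x|/\pi$.

Now let $1-r\leq n^{-0.06}$, and assume that $|x|\leq n^{-0.05}$ or $1-r\leq\exp(-n^{0.001})$. We claim that
\begin{equation}\label{eq:fine}
s\log|g(-r)/g(-t)|\leq-\eta\log R+o(1).
\end{equation}
In $\cW$ this follows from \eqref{eq:field} and \eqref{eq:maxmod}. If $|1-t|\leq n^{-10}$, only the factor $(1-t)^{k_2}$ varies by more than $1+o(1)$, and the claim is clear. In the remaining case $\log R\sim-\log(1-r)\geq n^{0.001}$. Then \eqref{eq:near} applies, since $k_2$ exceeds every other multiplicity by at least $2\eta/s$.

For these $r$, the functions $\zeta\mapsto s\log\bigl(g(-r)/g(-re^{(1-r)\zeta})\bigr)$ have bounded real part on $|\zeta|\leq\frac12$. This follows from Lemma~\ref{lem:field}, or from the factor $(1-t)^{k_2}$ when $1-r\leq n^{-11}$. They therefore form a normal family. By \eqref{eq:fine}, every limit has second derivative at least $\eta$ at $0$. Consequently \eqref{eq:fine} holds without the term $o(1)$, if $\eta$ is replaced by $\eta/2$.

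Put $\sigma^2=br/(1-r)^2$ for $F=H_0$, and $\sigma^2=br+\sqrt n\,r/(1-r)^2$ for $F=E_0$. For all $t$ we have
\[
|H_0(t)|\leq H_0(r)R^{-b/2},\qquad|E_0(t)|\leq E_0(r)\,e^{-cbrx^2}R^{-c\sqrt n}.
\]
The first bound follows from \eqref{eq:crude}. The second follows from \eqref{eq:fine} in its range. Outside that range $n^{0.51}\log R=o(brx^2)$, so the factor $(1+t)^b$ wins by \eqref{eq:crude}. In both cases
\begin{equation}\label{eq:dom}
|F(re^{ix})|\leq F(r)(1+c\sigma^2x^2)^{-3}.
\end{equation}
Cauchy's estimates, applied to \eqref{eq:bloch} and to the normal family, show also that the second derivative of $-\log F(re^{ix})$ at $x=0$ is $\asymp\sigma^2$. If $br\to\infty$, its third derivative is $o(\sigma^3)$ for $x=O(1/\sigma)$.

\step{Step 2: the coefficients are positive and log-concave.}
Let $F=\sum F_lt^l$ be $H_0$ or $E_0$. It suffices to prove $F_l>0$ and $F_l^2>F_{l-1}F_{l+1}$ along sequences $l=l_n\geq1$ that are constant or tend to infinity. For constant $l$ this follows from $F(t/b)\to e^t$.

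If $l\to\infty$, choose $r$ with $rF'(r)/F(r)=l$. This is possible because $F$ has a pole at $1$. Since $l\ll br/(1-r)$, we have $br\to\infty$. Put $f_l(x)=F(re^{ix})e^{-ilx}/(2\pi r^l)$. Then
\[
F_l=\int f_l(x)\,dx,\qquad F_l^2-F_{l-1}F_{l+1}=\iint f_l(x)f_l(x')\bigl(1-\cos(x-x')\bigr)\,dx\,dx' .
\]
Along a subsequence, $f_l(y/\sigma)/f_l(0)\to e^{-cy^2}$. By \eqref{eq:dom} and dominated convergence, both integrals are positive for large $n$. Since $F_0=1$, log-concavity gives $F_{i+j}\leq F_iF_j$.

\step{Step 3: the coefficient bound.}
By \eqref{eq:bloch}, $H_0(r)E_0(r)^3\leq(1-r)^{-b'}$ with $b'=5b$. Taking $r=j/(j+b')$ gives
\[
[t^j]H_0E_0^3\leq(1+j/b')^{b'}(1+b'/j)^j .
\]
For $1\le j\leq2b'$ this is at most $(3eb'/j)^j$, whereas $b_j\geq(a/j)^j$. For $j>2b'$ it is at most $(2ej/b')^{b'}$, whereas $b_j\geq\binom{a+j-1}{2b'}\geq(aj/4b'^2)^{b'}$. As $b'=o(a)$, the hypotheses of Lemma~\ref{lem:pos} hold. So $\Gamma_g$ is thin for large $n$.

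\subsection{Proof of Theorem~\ref{thm:main}}
By Lemma~\ref{lem:random} and Skorokhod's representation theorem, we can couple uniformly random $g_n\in\cP_n$ so that, almost surely, they are eventually typical and $sk_m\to X_m=\xi_m/\varphi(m)$ uniformly. Almost surely the $X_m$ are distinct, and $X_2$ avoids $\theta$ and the countable set of Case~2.

By Sections~\ref{ss:arith} and~\ref{ss:thin}, $\Gamma_{g_n}$ is eventually thin if $X_2>\max(\theta,X_3,X_4,\dots)$, and eventually arithmetic otherwise. Since $sN_n\to1$, this event eventually agrees with the condition in the theorem. Its probability is
\[
\int_\theta^\infty e^{-x}\prod_{m\geq3}\bigl(1-e^{-\varphi(m)x}\bigr)\,dx=\kappa .
\]
It is positive because $\theta<\infty$. Since $\theta\geq1$, keeping only $m=3,4,6$ gives
\[
\kappa\leq\int_0^{1/e}(1-y^2)^3\,dy<0.323 .
\]
This completes the proof. \qed

\end{document}
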